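\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ctop}{\chi_{\mathrm{top}}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\stmt}[2]{\medskip\noindent{\bf #1.} {\em #2}\medskip}

\title{Norm-Microstates for Log-Concave Random Matrices\\
and Free Equilibrium Trace-States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unitarily invariant log-concave tuples of random matrices which converge in
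distribution are shown to converge strongly. For every bounded set defined
by a linear matrix inequality we show that the free equilibrium trace-state
is unique, that it is the strong limit of uniformly distributed points, and
that topological free entropy equals free capacity.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In \cite{V2} Voiculescu attached two quantities to a self-adjoint generator
of a $C^*$-algebra. The free capacity $\kappa$ is the largest free entropy
over all trace-states. The topological free entropy $\ctop$ measures the
matrices which approximate the norms of polynomials. He proved
$\ctop\le\kappa$ and asked about equality. He also asked for information on
the {\em equilibrium trace-states}, those at which $\kappa$ is attained. He
treated two examples: the universal $n$-tuple of contractions, and the
semicircular system, for which he needed the theorem of Haagerup and
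Thorbj{\o}rnsen \cite{HT2}. (His question on the invariance of the
topological free entropy dimension now has a negative answer, by \cite{Sh}.)

Behind these questions is one about random matrices: when does convergence
of moments force convergence of norms? Our main result is that convexity and
symmetry suffice.

Call a random $n$-tuple of self-adjoint $N\times N$ matrices a {\em
log-concave ensemble} if its law is log-concave and invariant under
simultaneous unitary conjugation. Any invariant density $e^{-W}$ with $W$
convex is allowed, and $W$ may take the value $+\infty$. We write $\tr$ for
the normalized trace and $S_1,\dots,S_n$ for a free semicircular system.

\stmt{Theorem 1}{Let $X^{(N)}$ be log-concave ensembles, where $N$ runs
through an infinite set of integers. Suppose that for every noncommutative
polynomial $P$, $\tr P(X^{(N)})$ converges in probability to a constant
$\tau(P)$. Then there is a self-adjoint $n$-tuple $x$ in
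$C^*(S_1,\dots,S_n)$ with distribution $\tau$, and
\[
\|P(X^{(N)})\|\longrightarrow\|P(x)\|\quad\text{in probability}
\]
for every $P$, also with matrix coefficients.}

The Gaussian case is \cite{HT2}. Collins and Male \cite{CM} treated
independent invariant matrices. Guionnet and Shlyakhtenko \cite{GS} proved
convergence of norms for polynomial potentials which are strictly convex in
an operator sense, so that the associated diffusion contracts operator
norms. Ordinary convexity controls only the $2$-norm. For uniformly convex
and semi-concave potentials Jekel \cite{Je} obtained convergence in
distribution. Recent work on such models gives expansions of transport maps
\cite{JNP} and tail bounds \cite{DJ}. As far as we know, convergence of norms
was not known under ordinary convexity, even uniform convexity. Theorem~1
requires no formula for the potential, no smoothness, no strict convexity,
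and no relation between the potentials for different $N$.

Our second result concerns the questions of \cite{V2}. Let
\[
L(X)=1-\sum_{j=1}^n B_j\otimes X_j,\qquad
K_N=\{X\in(\fM_N^{sa})^n\mid L(X)\ge0\},
\]
where $B_j\in\fM_m^{sa}$, and assume $K_1$ is bounded. Let $A_L$ be the
universal unital $C^*$-algebra generated by a self-adjoint $n$-tuple $a$ with
$L(a)\ge0$. The contractions of \cite{V2} are one example, and the ball
$\sum X_j^2\le1$ is another. Such sets are the natural convex bodies of
noncommutative real algebraic geometry \cite{HM}.

\stmt{Theorem 2}{{\rm (i)} The $n$-tuple $a$ has exactly one equilibrium
trace-state $\tau_L\in TS(A_L)$.

{\rm (ii)} Let $x$ be the image of $a$ in the GNS representation of
$\tau_L$, and let $X^{(N)}$ be uniformly distributed on $K_N$. Then
$\tr P(X^{(N)})\to\tau_L(P)$ and $\|P(X^{(N)})\|\to\|P(x)\|$ in probability
for every $P$. Moreover $C^*(x)$ embeds in $C^*(S_1,\dots,S_n)$.

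{\rm (iii)} We have
\[
\ctop(a)=\kappa(a)=\ctop(x)=\kappa(x)
=\lim_{N\to\infty}\Big(N^{-2}\log\vol K_N+\frac n2\log N\Big).
\]}

The proof of Theorem 1 has two parts. In section \ref{sec2} we show that an
equivariant Lipschitz function of Gaussian matrices is close in operator norm
to a polynomial of bounded degree. This is a matrix form of the inequalities
of Haagerup \cite{Ha} and Bo\.zejko \cite{Boz} and of Biane's free
ultracontractivity \cite{Bi}. In section \ref{sec3} we show that a bounded
log-concave ensemble is essentially such a function. There we combine
Caffarelli's contraction theorem \cite{Ca}, the heat flow maps of
\cite{KM,KP}, and a covariance estimate for the tilted measures which appear
in Eldan's localization \cite{El}. Section \ref{sec4} removes the boundedness
assumption. Sections \ref{sec5} and \ref{sec6} prove Theorem 2.

\section{Notation and Standard Inequalities}
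\label{sec1}

Fix $n$ and put $\cH=(\fM_N^{sa})^n$. For $X,Y\in\cH$ let
\[
\|X\|=\max_j\|X_j\|,\qquad \|X\|_2^2=\sum_j\tr X_j^2,\qquad
\langle X,Y\rangle=N\sum_j\Tr X_jY_j .
\]
The Euclidean norm of this inner product is $|X|=N\|X\|_2$. We use the same
notation for single matrices. Gradients and Lipschitz constants refer to
$|\cdot|$. The standard Gaussian vector $G$ of $\cH$ is an $n$-tuple of
independent GUE matrices. A map is {\em equivariant} if it commutes with
unitary conjugation. The letter $C$ denotes constants depending only on $n$,
and from section \ref{sec5} on also on $L$. Free entropies and volumes are
normalized as in \cite{V1,V2}.

Log-concavity is preserved by linear maps, convolution and conditioning on
convex sets. We shall also use the following known results.

\medskip\noindent
(a) $\Prob(\|G_j\|>2+r)\le2Ne^{-Nr^2/2}$ for $r>0$ (\cite{HT1}).

\medskip\noindent
(b) For $q\ge2$ we have
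$\|f(G)-\E f(G)\|_{L^q}\le C\sqrt q\,\big\||\nabla f|(G)\big\|_{L^q}$
(\cite{Pi}). Also $\Var f(G)\le\E|\nabla f(G)|^2$.

\medskip\noindent
(c) If $X$ is log-concave, $\nu$ is a norm and
$\Prob(\nu(X)\le r)\ge2/3$, then
$\Prob(\nu(X)>tr)\le\frac23\,2^{-(t+1)/2}$ for $t\ge1$ (\cite{Bo}). In
particular the median and the moments of $\nu(X)$ are comparable.

\medskip\noindent
(d) Suppose a probability measure is $e^{-|X|^2/2s}$ times a log-concave
measure. Then $1$-Lipschitz functions have variance at most $s$ (\cite{BL}).
If the measure has a density, the Brenier map from the standard Gaussian
measure to it is $\sqrt s$-Lipschitz (\cite{Ca}).

\section{Lipschitz Functions of Gaussian Matrices}
\label{sec2}

For matrix-valued functions on $\cH$ put
$(F,F')=\E\tr F(G)F'(G)^*$ and $\|F\|_{L^2}=(F,F)^{1/2}$. Note that
$\E\|F(G)\|\le\sqrt N\|F\|_{L^2}$.

\stmt{Fact 1}{Given $\e>0$ there are $d_0,N_0,C_\e$, depending only on $n$
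and $\e$, with the following property. If $N\ge N_0$ and
$F:\cH\to\fM_N^{sa}$ is equivariant and $1$-Lipschitz, then there is a
self-adjoint noncommutative polynomial $Q$ of degree at most $d_0$, with
coefficients bounded by $C_\e\|F\|_{L^2}$, such that}
\[
\E\|F(G)-Q(G)\|\le\e .
\]

The proof occupies this section. All estimates are for large $N$ and are
uniform in $F$. We put $D=(\log N)^2$ and
$\ell=\lfloor\sqrt{\log N}\rfloor$.

\subsection*{Smoothing}

Let $G'$ be an independent copy of $G$ and
$G_\phi=G\cos\phi+G'\sin\phi$. The Ornstein--Uhlenbeck semigroup is given by
$P_tF(G)=\E[F(G_\theta)\mid G]$, where $\cos\theta=e^{-t}$, so that
$\theta\le\sqrt{2t}$. We have
\[
F(G_\theta)-F(G)=\int_0^\theta F'(G_\phi)\dot G_\phi\,d\phi ,
\]
and $\dot G_\phi$ is a copy of $G$ independent of $G_\phi$. Let
$J:\cH\to\fM_N^{sa}$ be a linear contraction and $v\in{\mathbb C}^N$ a unit
vector. Then $v^*(JG)v$ is a centered Gaussian of variance at most $1/N$.
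The unit sphere has a $1/4$-net with at most $9^{2N}$ points, so
$\E\|JG\|\le C$. Hence
\begin{equation}\label{smooth}
\E\|F(G)-P_tF(G)\|\le C\sqrt t .
\end{equation}

Let $F=\sum_{d\ge0}F_d$ be the Wiener chaos expansion, so that
$P_tF=\sum e^{-td}F_d$. Each $F_d$ is equivariant, and $F_0$ is a scalar.
Applying the Poincar\'e inequality in (b) to the $N^2$ coordinates of $F$
gives
\begin{equation}\label{poinc}
\sum_{d\ge1}\|F_d\|_{L^2}^2\le1 .
\end{equation}

\subsection*{Wick Monomials}

A {\em monomial} is an expression $M=w_0\Tr(w_1)\cdots\Tr(w_k)$. Here the
$w_r$ are words in $X_1,\dots,X_n$, and $w_1,\dots,w_k$ are nonempty and are
taken up to rotation and order. We write $\wick M$ for the Wick ordering of
$M(G)$. By the first fundamental theorem of invariant theory \cite{Pr},
$F_d$ is a linear combination of the $\wick M$ with $M$ of degree $d$.

Number the letters of $M$ from $1$ to $d$, and close $w_0$ into a cycle
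through an extra point $0$. This encodes $M$ by a pair
$(\sigma,i)\in{\mathfrak S}_{d+1}\times\{1,\dots,n\}^d$. The monomials
correspond to the orbits of ${\mathfrak S}_d$ on such pairs. Let $a_M$ be the
order of the stabilizer and put $e_M=a_M^{-1/2}\wick M$.

Let $|\rho|$ denote $d+1$ minus the number of cycles of
$\rho\in{\mathfrak S}_{d+1}$, and consider the kernel
\[
{\mathcal K}\big((\sigma,i),(\sigma',i')\big)
=\delta_{ii'}N^{-|\sigma^{-1}\sigma'|}.
\]
The Wick formula gives
\[
(\wick M,\wick{M'})=\sum_{\pi\in{\mathfrak S}_d}
{\mathcal K}\big((\sigma,i),\pi\cdot(\sigma',i')\big).
\]
So the Gram matrix of the $e_M$ is the matrix of ${\mathcal K}$ on the
${\mathfrak S}_d$-invariant functions, in the orthonormal basis of normalized
indicators of orbits. For $d\le D$,
\begin{equation}\label{gram}
\|{\mathcal K}-1\|\le\sum_{\rho\ne1}N^{-|\rho|}
=\prod_{j=1}^d\Big(1+\frac jN\Big)-1\le\frac{2d^2}N .
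\end{equation}
Thus for $1\le d\le D$ we can write $F_d=\sum c_Me_M$ with
$\|c\|_{\ell^2}\le2\|F_d\|_{L^2}\le2$. Decompose
$F_d=F_d^{\rm sh}+F_d^{\rm lo}$, where $F_d^{\rm sh}$ collects the monomials
having a factor $\Tr(w)$ of length $|w|\le\ell$.

\subsection*{Short Traces}

Let $A$ be a scalar function in the chaos of order $a\ge1$, and $B$ a
matrix-valued function in the chaos of order $d-a$. Write
$G=\sqrt\theta\,G'+\sqrt{1-\theta}\,G''$ with independent $G',G''$ and
$\theta=1/(d+1)$. Then
\[
\E[A(G')B(G'')\mid G]=\theta^{a/2}(1-\theta)^{(d-a)/2}\,\wick{AB}(G).
\]
For fixed $G''$, the function $G'\mapsto\tr F(G)B(G'')^*$ has Lipschitz
constant at most $\|B(G'')\|_2/N$. Since $A(G')$ has mean zero, the
Poincar\'e inequality in the variable $G'$ yields
\begin{equation}\label{short1}
|(F,\wick{AB})|\le C(d+1)^{a/2}N^{-1}\|A\|_{L^2}\|B\|_{L^2}.
\end{equation}

Put $\hat c_M=(F,e_M)$. Fix $w$ with $1\le|w|\le\ell$, and let $b$ be a unit
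vector supported on the monomials of degree $d$ of the form $M=M'\Tr(w)$.
Then $\sum b_Me_M=\wick{AB}$, where
\[
A=\wick{\Tr(w)},\qquad B=\sum b_M(a_{M'}/a_M)^{1/2}e_{M'} .
\]
We have $a_{M'}\le a_M$ and $a_{\Tr(w)}\le\ell$. So (\ref{gram}) gives
$\|B\|_{L^2}\le2$ and $\|A\|_{L^2}^2\le2\ell$. By (\ref{short1}), the sum of
$|\hat c_M|^2$ over the monomials containing $\Tr(w)$ is at most
$C\ell(d+1)^\ell N^{-2}$.

There are at most $\ell n^\ell$ such words $w$, and
$(n(D+1))^\ell=N^{o(1)}$. Also $\|c-\hat c\|_{\ell^2}\le4d^2/N$ by
(\ref{gram}). Therefore $\|F_d^{\rm sh}\|_{L^2}\le N^{-1+o(1)}$, and
\begin{equation}\label{short}
\sum_{1\le d\le D}\E\|F_d^{\rm sh}(G)\|\le N^{-1/2+o(1)}.
\end{equation}

\subsection*{Long Traces}

We compare with a single GUE matrix $g$. Let
$U_m(x)=\sum_j(-1)^j\binom{m-j}jx^{m-2j}$ be the Chebyshev polynomials, and
put $\xi_m=\wick{\Tr g^m}$. The use of $U_m$ in moment estimates is familiar
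from \cite{FS}.

The expectation of a product of traces of powers of $g$ is a sum over
pairings of the letters, with positive weights. Contracting two adjacent
letters deletes them and leaves the weight unchanged, because $\E g^2=1$. By
inclusion--exclusion, replacing a block $g^m$ by $U_m(g)$ therefore retains
exactly the pairings which join no two adjacent letters of that block. Wick
ordering a block retains exactly the pairings with no pair inside it, and
this is a smaller family.

From $U_m(2\cosh\phi)=\sum_{j=0}^me^{(m-2j)\phi}$ we get
$|U_m(x)|\le(m+1)\exp\big(m\sqrt{(|x|-2)_+}\big)$. By (a),
\begin{equation}\label{cheb}
\E\|U_m(g)\|^q\le C(m+1)^q\qquad\text{if }mq\le N^{1/5}.
\end{equation}
For $m\ge1$, $\xi_m$ has mean zero and $|\nabla\xi_m|=m\|\wick{g^{m-1}}\|_2$.
For even $q$ the comparison of pairings gives
\[
\E\|\wick{g^{m-1}}\|_2^q\le\E\tr(\wick{g^{m-1}})^q\le\E\tr U_{m-1}(g)^q .
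\]
So (b) and (\ref{cheb}) give, in the same range,
\begin{equation}\label{xi}
\|\xi_m\|_{L^q}\le C\sqrt q\,m^2 .
\end{equation}

Now fix $\sigma\in{\mathfrak S}_{d+1}$, describing a word of length $m_0$ and
traces of lengths $m_1,\dots,m_k$. Let
$H=\sum_if(i)\wick{M_{\sigma,i}}$ and $p=\lceil\log N\rceil$. Expand
$\E\tr(HH^*)^p$ by the Wick formula. Only pairings with no pair inside one of
the $2p$ factors occur. Each contributes its weight for the single matrix
$g$, multiplied by a complete contraction of $2p$ tensors $f$ or $\bar f$.

No tensor is contracted with itself. Contracting two tensors along all their
common indices gives a tensor whose $\ell^2$-norm is at most the product of
their norms. So each complete contraction is at most $\|f\|_{\ell^2}^{2p}$ in
absolute value. Enlarging the family of pairings, we obtain
\[
\E\tr(HH^*)^p\le\|f\|_{\ell^2}^{2p}\;
\E\big[\tr\big(U_{m_0}(g)^{2p}\big)\,\xi_{m_1}^{2p}\cdots\xi_{m_k}^{2p}\big].
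\]
Put $q=2p(k+1)$, which is at most $C(\log N)^3$. H\"older's inequality,
(\ref{cheb}) and (\ref{xi}) give
\[
\E\|H\|\le\big(N\,\E\tr(HH^*)^p\big)^{1/2p}
\le C(d+1)(C\sqrt q\,d^2)^k\|f\|_{\ell^2}.
\]

In $F_d^{\rm lo}$ we have $k\le d/\ell$. For each $k$ there are at most $d^k$
choices of the lengths. For each choice fix one $\sigma$, represent each
monomial of that shape by one $i$, and put $f(i)=a_M^{-1/2}c_M$. Then
$\|f\|_{\ell^2}\le2$. Since $C\sqrt q\,d^3\le(\log N)^8$, summing gives
\begin{equation}\label{long}
\E\|F_d^{\rm lo}(G)\|\le C(d+1)(\log N)^{8d/\ell}\qquad(1\le d\le D).
\end{equation}

\subsection*{End of the Proof}

Fix $t>0$ so that (\ref{smooth}) is at most $\e/2$. By (\ref{poinc}), the
terms of $P_tF$ with $d>D$ contribute at most $\sqrt Ne^{-tD}=o(1)$ to the
expected operator norm. The terms $F_d^{\rm sh}$ contribute $o(1)$ by
(\ref{short}). For large $N$ we have $(\log N)^{8/\ell}\le e^{t/2}$. So by
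(\ref{long}) the terms $F_d^{\rm lo}$ with $d_0<d\le D$ contribute at most
$C\sum_{d>d_0}(d+1)e^{-td/2}$. Choose $d_0$ so that this is at most $\e/4$.

Once $\ell\ge d_0$, the remaining monomials contain no traces. What is left
of $P_tF$ is
\[
\sum_{|w|\le d_0}e^{-t|w|}c_w\wick w ,
\]
where $|c_w|\le2\|F\|_{L^2}$ for all $w$, and $|c_w|\le2$ for nonempty $w$.
Each $\wick w$ is a fixed finite sum of terms
$\pm N^{-2j}\tr(w_1)\cdots\tr(w_k)w_0$ with $j\ge0$. The normalized traces of
words in $G$ converge to constants in every $L^q$. So there is a fixed
polynomial $Q_w$ of degree at most $|w|$ with $\E\|\wick w-Q_w(G)\|\to0$. The
self-adjoint part of $\sum e^{-t|w|}c_wQ_w$ is the required $Q$.

\section{Log-Concave Ensembles as Lipschitz Images}
\label{sec3}

Let $\cH_0\subset\cH$ consist of the tuples with $\tr X_j=0$ for all $j$, and
let $G_0$ be the projection of $G$ onto $\cH_0$. We assume $N\ge2$.

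\stmt{Fact 2}{Let $\mu$ be the law of a log-concave ensemble supported in
$\{X\in\cH_0\mid\|X\|\le R\}$. There is an equivariant $CR$-Lipschitz map
$T:\cH\to\cH_0$ such that the law of $T(G)$ is at most $(1-\e_N)^{-1}\mu$,
where $\e_N=\Prob(\|G_0\|>3)\to0$.}

We may assume $R=1$. For $s>0$ let $p_s$ be the density on $\cH_0$ of
$X+\sqrt s\,G_0$, where $X$ has law $\mu$ and is independent of $G$. For
$y\in\cH_0$ let $\mu_y$ be the probability measure proportional to
$\exp(\langle y,X\rangle/s-|X|^2/2s)\,\mu(dX)$. Then
\begin{equation}\label{hess}
\nabla^2\log p_s(y)=-s^{-1}+s^{-2}\Cov(\mu_y).
\end{equation}

\subsection*{The Covariance Estimate}

{\em We claim that if $\sqrt s\ge64n$ and $\|y\|\le4\sqrt s$, then
$\Cov(\mu_y)\le C$, with $C$ independent of $s$.}

Give $SU(N)$ the bi-invariant metric in which $t\mapsto e^{itH}U$ has speed
$|H|$. Its Ricci curvature is $1/2$. For $A,Z\in\cH_0$ put
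$b_{A,Z}(U)=\langle A,UZU^*\rangle$. Differentiating along these geodesics
gives
\begin{gather}
|\nabla b_{A,Z}|=\Big|\sum_j[UZ_jU^*,A_j]\Big|
\le2\sqrt n\min(\|Z\|\,|A|,\ \|A\|\,|Z|),\label{grad}\\
\|\nabla^2b_{A,Z}\|\le4n\|A\|\,\|Z\|.\notag
\end{gather}
For $X\in\cH_0$ with $\|X\|\le1$ and $0\le\lambda\le1$, let $\nu_{X,\lambda}$
be the probability measure on $SU(N)$ proportional to
$\exp(\lambda b_{y,X}/s)\,dU$. The Hessian of the exponent has norm at most
$16n/\sqrt s\le1/4$. By the Bakry--\'Emery criterion \cite{BE}, each of these
measures $\nu$ satisfies
\begin{equation}\label{be}
\Var_\nu f\le4\int|\nabla f|^2\,d\nu .
\end{equation}

Write $\nu_X=\nu_{X,1}$. Since $\mu$ is invariant, the conditional law of
$\mu_y$ on the orbit of $X$ is the image of $\nu_X$ under $U\mapsto UXU^*$.
Fix $A\in\cH_0$ with $|A|=1$. By (\ref{grad}) and (\ref{be}), the variance of
$\langle A,\cdot\rangle$ on each orbit is at most $16n$. It remains to bound
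the variance under $\mu_y$ of the conditional mean
\[
m(X)=\int b_{A,X}\,d\nu_X .
\]
By (d) it suffices to show that $m$ is $C/\sqrt s$-Lipschitz on the convex
set $\{X\in\cH_0\mid\|X\|\le1\}$.

The derivative of $m$ in the direction $Z\in\cH_0$ is
\begin{equation}\label{deriv}
\int b_{A,Z}\,d\nu_X+s^{-1}\Cov_{\nu_X}(b_{A,X},b_{y,Z}).
\end{equation}
By (\ref{grad}) and (\ref{be}), the second term is at most
$64n|Z|/\sqrt s$ in absolute value.

To estimate the first term, let $v,w$ be unit vectors and
$\nu=\nu_{X,\lambda}$. The function $w^*Uv$ has mean zero under $\nu$,
because $\nu$ is invariant under the center of $SU(N)$. It is
$N^{-1/2}$-Lipschitz, so $\int|w^*Uv|^2d\nu\le8/N$. Diagonalizing $Z_j$ and
$A_j$, we get
\[
\int\big|[UZ_jU^*,A_j]\big|^2d\nu\le4N\int\Tr(UZ_j^2U^*A_j^2)\,d\nu
\le32N^{-2}|Z_j|^2|A_j|^2 .
\]
Hence $\|\nabla b_{A,Z}\|_{L^2(\nu)}\le6|Z|/N$. On the other hand
$|X|\le\sqrt n\,N$, so $|\nabla b_{y,X}|\le8n\sqrt s\,N$. Therefore
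\[
\Big|\frac d{d\lambda}\int b_{A,Z}\,d\nu_{X,\lambda}\Big|
=s^{-1}\big|\Cov_{\nu_{X,\lambda}}(b_{A,Z},b_{y,X})\big|
\le192n|Z|/\sqrt s .
\]
At $\lambda=0$ the integral vanishes, since $Z$ is traceless. So
(\ref{deriv}) is at most $256n|Z|/\sqrt s$ in absolute value, and the claim
is proved.

\subsection*{The Transport Map}

Fix $s$, depending only on $n$, so large that the claim and (\ref{hess}) give
$\nabla^2\log p_s\le-1/2s$ on the invariant convex set
\[
\Omega=\{y\in\cH_0\mid\|y\|\le4\sqrt s\}.
\]
This set has $p_s$-probability at least $1-\e_N$. By (d), the Brenier map
$T_1$ from the law of $G_0$ to $p_s$ conditioned on $\Omega$ is
$\sqrt{2s}$-Lipschitz. It is equivariant by uniqueness.

For $r>0$, log-concavity of $p_r$ and (\ref{hess}) give
$-1/r\le\nabla^2\log p_r\le0$. So the equivariant vector fields
$-\frac12\nabla\log p_r$ are Lipschitz and monotone. By the heat equation,
their flow from time $r$ to time $s$ carries $p_r$ to $p_s$. By monotonicity
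it does not decrease distances. Its inverse $T_{2,r}$ is therefore
equivariant and $1$-Lipschitz (compare \cite{KM,KP}).

The law of $T_{2,r}T_1(G_0)$ is at most $(1-\e_N)^{-1}p_r$. The maps
$T_{2,r}T_1$ are $\sqrt{2s}$-Lipschitz, and they vanish at $0$ by
equivariance. Take a locally uniform limit along a sequence $r\to0$, and
compose it with the projection onto $\cH_0$. This is the map $T$ of Fact 2.

\section{The Convergence of Norms}
\label{sec4}

We first show that the operator norm is automatically bounded.

\stmt{Fact 3}{Every log-concave ensemble satisfies
$\E\|X\|\le C\,\E\|X\|_2$.}

We may assume that $N$ is large. Passing to the traceless part, we may also
assume $X\in\cH_0$ and that $X$ is not identically $0$. Put
$\sigma=\E\|X\|_2$. Choose $R>0$ with $\Prob(\|X\|\le R)\ge3/4$ and
$\Prob(\|X\|\ge R)\ge1/4$.

Apply Fact 2 to $X$ conditioned on $\|X\|\le R$. By (c), the coordinates of
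the resulting map $T$ have $L^2$-norm at most $C\sigma$. Apply Fact 1 to
these coordinates, divided by $CR$, with a small $\e$ depending only on $n$.
This gives
\[
\E\|T(G)\|\le R/1000+C\sigma .
\]
By Markov's inequality, $\Prob(\|X\|\le R_1)\ge2/3$ for
$R_1=R/10+C\sigma$, with a new constant $C$. Now (c) gives
$\Prob(\|X\|>3R_1)\le1/6$, so $R\le3R_1$. Hence $R\le C\sigma$ and
$R_1\le C\sigma$. Another application of (c) proves Fact 3.

\medskip
{\em We now prove Theorem 1.} The traces $\tr X_j^{(N)}$ converge in
probability to constants, so we may replace $X^{(N)}$ by its traceless part.
By (c) the numbers $\E\|X^{(N)}\|_2$ are bounded. By Fact 3 so are the
numbers $\E\|X^{(N)}\|$. Conditioning on $\|X^{(N)}\|\le R$ preserves the
hypotheses, and for large $R$ it discards an event of uniformly small
probability. So we may assume $\|X^{(N)}\|\le R$.

Let $T_N$ be the maps given by Fact 2. The total variation distance between
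the laws of $T_N(G)$ and $X^{(N)}$ tends to $0$. For each $k$ and all large
$N$, Fact 1 gives $n$-tuples of self-adjoint polynomials $Q_{k,N}$ with
\[
\E\|T_N(G)-Q_{k,N}(G)\|\le1/k .
\]
Their degrees and coefficients are bounded independently of $N$. Every
subsequence therefore has a further subsequence along which $Q_{k,N}\to Q_k$
for all $k$.

By \cite{HT2}, the traces and norms of polynomials in $G$ converge to those
in $S=(S_1,\dots,S_n)$, also with matrix coefficients. In particular
$\|Q_k(S)-Q_l(S)\|\le1/k+1/l$. So $Q_k(S)$ converges in norm to a
self-adjoint tuple $x$ in $C^*(S)$. Letting first $N$ and then $k$ tend to
infinity, we find that the traces and norms of $P(T_N(G))$ converge in
probability, along the subsequence, to those of $P(x)$.

Thus $x$ has distribution $\tau$. The trace on $C^*(S)$ is faithful, so
$\|P(x)\|$ depends only on $\tau$, and not on the subsequence. This proves
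Theorem 1.

\section{Large Subsets of $K_N$}
\label{sec5}

Since $K_1$ is bounded, applying states shows that $L(X)\ge0$ implies
$\|X\|\le R$ for a fixed $R$, in any $C^*$-algebra. We add the diagonal
blocks $1\pm X_j/R$ to $L$. This changes neither $K_N$ nor $A_L$. Put
\[
\psi(X)=\|L(X)_-\|_2 ,
\]
using the normalized trace of $\fM_m\otimes\fM_N$. This is the distance from
$L(X)$ to the positive cone. So $\psi$ is convex, and
$|\psi(X)-\psi(Y)|\le C\|X-Y\|_2$.

If $\psi(X)\le\delta$, then $L(X)$ has at most $m\delta N$ eigenvalues below
$-\sqrt\delta$. The components of the corresponding eigenvectors span a
subspace of ${\mathbb C}^N$ of dimension at most $m^2\delta N$. Hence there
is a projection $\Pi$ with
\begin{equation}\label{compress}
\tr(1-\Pi)\le m^2\delta,\qquad
(1\otimes\Pi)\big(L(X)+\sqrt\delta\big)(1\otimes\Pi)\ge0 .
\end{equation}
It follows that $\Pi X\Pi/(1+\sqrt\delta)\in K_N$.

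\subsection*{Thickening}

Truncating the spectra of the $X_j$ to $[-R,R]$ moves $X$ by at most
$C\psi(X)$ in $2$-norm. Together with (\ref{compress}), this shows that
$\psi(X)\le\delta$ implies that $X$ is within $\rho=C(\sqrt\delta+\delta)$ of
$K_N$ in $2$-norm.

The dual Sudakov inequality \cite[\S3.3]{LT} says that a $|\cdot|$-ball of
radius $r$ is covered by $\exp\big(C(r\,\E\|G\|/\eta)^2\big)$ operator norm
balls of radius $\eta$. Take $r=\rho N$ and $\eta=\sqrt\rho$. Since $K_N$ is
convex and contains an operator norm ball of fixed radius about $0$, the set
$\{\psi\le\delta\}$ is covered by $e^{C\rho N^2}$ translates of
$(1+C\sqrt\rho)K_N$. Thus
\begin{equation}\label{thick}
\vol\{\psi\le\delta\}\le
\exp\big(C(\delta^{1/4}+\delta)N^2\big)\vol K_N .
\end{equation}

\subsection*{Two Large Sets Are Close}

The next argument is a stability form of the transport proof of the
Brunn--Minkowski inequality \cite{Mc,FMP}. Unitary invariance makes it
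independent of the dimension.

\stmt{Fact 4}{Given $R'$ and $\e>0$ there are $u>0$ and $N_0$ with the
following property. Let $N\ge N_0$, and let $E_0,E_1$ be unitarily invariant
Borel subsets of $\{\|X\|\le R',\ \psi(X)\le u\}$, each of volume at least
$e^{-uN^2}\vol K_N$. Then their distance in $2$-norm is less than $\e$.}

Suppose there are counterexamples with $N\to\infty$ and $u\to0$. In this
proof constants may depend on $R'$.

Let $T=\nabla\varphi$ be the Brenier map from the uniform measure on $E_0$ to
the uniform measure on $E_1$. By uniqueness we may take the convex function
$\varphi$ to be invariant. Almost everywhere on $E_0$, $T$ has an Alexandrov
derivative $T'$, with eigenvalues $\lambda_i>0$ satisfying
$\prod\lambda_i=\vol E_1/\vol E_0$. The map $M=(\mathrm{id}+T)/2$ is
injective, and for Borel sets $E\subset E_0$ we have (\cite{Mc})
\begin{equation}\label{bm}
\vol M(E)\ge\int_E\prod_i\frac{1+\lambda_i}2
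=\Big(\frac{\vol E_1}{\vol E_0}\Big)^{1/2}
\int_E\prod_i\frac{1+\lambda_i}{2\sqrt{\lambda_i}} .
\end{equation}
By convexity $M(E_0)\subset\{\psi\le u\}$. So (\ref{thick}) and Markov's
inequality show that on at least half of $E_0$
\[
\sum_i\log\frac{1+\lambda_i}{2\sqrt{\lambda_i}}=o(N^2).
\]
The summands are nonnegative. Hence at such a point $X$ all but $o(N^2)$ of
the $\lambda_i$ are $1+o(1)$.

Put $Z=T(X)-X$ and $z=(\tr Z_j)_j\in{\mathbb R}^n$. Differentiating the
equivariance relation gives, for self-adjoint $H$,
\[
i[H,Z]=(T'-1)\,i[H,X].
\]
So the map $H\mapsto i[H,Z]$ has norm $o(1)$ on a subspace of codimension
$o(N^2)$. Its norm on the whole space is at most $C$. Its squared
Hilbert--Schmidt norm is therefore $o(N^2)$. This squared norm equals
$2N^2\|Z-z1\|_2^2$, so $\|Z-z1\|_2=o(1)$.

It remains to exclude a translation by scalars. We have $\|Z\|_2\ge\e$, and
$z$ is bounded. Divide the range of $z$ into at most $N$ cubes of diameter
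$o(1)$. We find a bounded $\alpha\in{\mathbb R}^n$ with
$\sum\alpha_j^2\ge\e^2/9$, and a set $E\subset E_0$ of relative measure at
least $1/2N$, on which $\|Z-2\alpha1\|_2=o(1)$. By (\ref{bm}),
\[
\vol M(E)\ge e^{-o(N^2)}\vol K_N .
\]
Every $Y\in M(E)$ satisfies $\|Y\|\le R'$ and $\psi(Y\pm\alpha1)=o(1)$.

For $0<\theta<1$ consider the linear map
\[
\Phi(Y)_j=Y_j+\theta\alpha_j\sum_k\alpha_kY_k .
\]
Its determinant is $(1+\theta\sum\alpha_j^2)^{N^2}$. Let $Y\in M(E)$ and
$B=\sum\alpha_jB_j$. Apply (\ref{compress}) to both of $Y\pm\alpha1$. We
obtain a compression $Y'$ of $Y$ to a subspace of codimension $o(N)$, and
$\eta=o(1)$, such that
\[
\Lambda=L(Y')+\eta\ge\pm B\otimes1 .
\]
Then $B\otimes1=\Lambda^{1/2}W\Lambda^{1/2}$ for a contraction $W$, so
$\|(B\otimes1)v\|\le C(v^*\Lambda v)^{1/2}$. Put $h=\sum\alpha_kY'_k$. For
unit vectors $v$,
\[
v^*\big(L(\Phi(Y'))+\eta\big)v=v^*(\Lambda-\theta B\otimes h)v
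\ge v^*\Lambda v-C\theta(v^*\Lambda v)^{1/2}\ge-C_1\theta^2 ,
\]
with $C_1$ independent of $\theta$. Consequently $\psi=o(1)$ on
$(1+C_1\theta^2)^{-1}\Phi(M(E))$. By (\ref{thick}),
\[
(1+\theta\e^2/9)^{N^2}(1+C_1\theta^2)^{-nN^2}\le e^{o(N^2)} .
\]
This is false for a small fixed $\theta$, and Fact 4 is proved.

\section{The Equilibrium Trace-State}
\label{sec6}

To compare different values of $N$ we use penalized ensembles. For
$\beta\ge1$ let $\mu_{N,\beta}$ have density
\[
Z_{N,\beta}^{-1}\exp\Big(-N^2\Big(\beta\psi(X)^2
+\frac1{2\beta}\|X\|_2^2\Big)\Big).
\]
The potential is invariant and uniformly convex. Its gradient is Lipschitz,
uniformly in $N$. This gradient is linear in $X$ and $L(X)_-$, so on operator
norm balls it is uniformly approximable by polynomials. Under these
hypotheses Jekel's theorem \cite[Theorem 4.1]{Je} says that $\tr P(X)$
converges in probability to a constant $\tau_\beta(P)$, for every $P$.

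Integrating over $K_N$ gives a lower bound for $Z_{N,\beta}$, and
(\ref{thick}) gives an upper bound. For large $N$ we find
\begin{equation}\label{part}
\big|\log Z_{N,\beta}-\log\vol K_N\big|\le\omega(\beta)N^2,
\qquad\text{where }\omega(\beta)\to0\text{ as }\beta\to\infty .
\end{equation}
The same estimates show that for each $u>0$, once $\beta$ is large,
$\mu_{N,\beta}(\psi>u)\to0$.

The condition $\psi\le1$ bounds $\|X\|_2$. So by (c) and Fact 3 there is
$R'>R$, independent of large $\beta$, such that
$\mu_{N,\beta}(\|X\|\le R')\ge1/2$ for large $N$. The density of
$\mu_{N,\beta}$ is at most $Z_{N,\beta}^{-1}$. Hence, given $P,\e,u$, for
large $\beta$ and then large $N$ the invariant set
\[
\{X\mid\|X\|\le R',\ \psi(X)\le u,\ |\tr P(X)-\tau_\beta(P)|\le\e/2\}
\]
has volume at least $e^{-uN^2}\vol K_N$.

On $\{\|X\|\le R'\}$ the function $\tr P$ is Lipschitz for the $2$-norm,
uniformly in $N$. So Fact 4 gives the following. {\em For all $P$ and $\e>0$
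there is $u>0$ such that, for large $\beta$ and then large $N$,}
\begin{equation}\label{ld}
\vol\{\|X\|\le R',\ \psi(X)\le u,\ |\tr P(X)-\tau_\beta(P)|>\e\}
<e^{-uN^2}\vol K_N .
\end{equation}

\subsection*{The Limit of Uniform Points}

By (\ref{ld}), for large $\beta$ most points of $K_N$ satisfy
$|\tr P(X)-\tau_\beta(P)|\le\e$. Hence $\tau_\beta(P)$ has a limit
$\tau_L(P)$ as $\beta\to\infty$, and uniformly distributed points of $K_N$
converge in distribution to $\tau_L$, in probability. Points of $K_N$ are
representations of $A_L$, so $\tau_L\in TS(A_L)$. The uniform measure on
$K_N$ is a log-concave ensemble. Theorem 1 now gives assertion (ii).

The quantity $N^{-2}\log Z_{N,\beta}+\frac n2\log N$ converges as
$N\to\infty$. To see this, let the coefficient of $\psi^2$ vary from $0$ to
$\beta$. At $0$ the integral is Gaussian. The derivative with respect to the
coefficient is $-\E\psi^2$. This is bounded by its Gaussian value, and it
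converges by Jekel's theorem, Fact 3 and (c). By (\ref{part}), the limit
\[
v=\lim_{N\to\infty}\Big(N^{-2}\log\vol K_N+\frac n2\log N\Big)
\]
exists. It is finite, since $K_N$ lies between two operator norm balls.

\subsection*{Uniqueness}

Let $\tau\in TS(A_L)$. The free entropy $\chi(a;\tau)$ may be computed with
the norm cut-off $R'$ (\cite[Proposition 2.4]{V1}). For any $u>0$,
sufficiently accurate microstates for $\tau$ satisfy $\psi\le u$. So
$\chi(a;\tau)\le v$ by (\ref{thick}).

The microstates for $\tau_L$ include most of $K_N$. Hence
$\chi(a;\tau_L)=v$.

If $\tau\ne\tau_L$, choose $P$ and $\e>0$ with
$|\tau(P)-\tau_L(P)|>3\e$. For large $\beta$, sufficiently accurate
microstates for $\tau$ lie in the set in (\ref{ld}). So
$\chi(a;\tau)\le v-u$. This proves (i), and $\kappa(a)=v$.

\subsection*{The Equality $\ctop=\kappa$}

The trace-states of $C^*(x)$ are trace-states of $A_L$, and they include
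$\tau_L$. So $\kappa(x)=v$. By (ii), most points of $K_N$ are
norm-microstates for $x$, whence $\ctop(x)\ge v$.

Every point of $K_N$ is a norm-semi-microstate for $a$, in the sense of
\cite[7.1]{V2}. Moreover, norm-microstates for $a$ exist. Indeed, compress a
faithful representation of $A_L$ to an increasing, exhausting sequence of
finite-dimensional subspaces. The compressions satisfy $L\ge0$, and the norms
of polynomials in them converge to the norms in $A_L$. By \cite[7.1]{V2} we
get $\ctop(a)\ge v$.

The inequality $\ctop\le\kappa$ of \cite[section 3]{V2} supplies the two
upper bounds. This proves (iii), and completes the proof of Theorem 2.

\section{Concluding Remarks}

\subsection{The Hypotheses of Theorem 1}

Neither hypothesis can be dropped. Let $g$ be a GUE matrix and $v$ a unit
vector. Then $g+5vv^*$ converges in distribution to a semicircular element,
but its norm stays above $3$. If $v$ is fixed, its law is log-concave. If $v$
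is independent of $g$ and uniformly distributed, its law is unitarily
invariant.

\subsection{Convex Potentials}

Theorem 1 applies whenever convergence in distribution is known. In
particular, all the convex matrix models of \cite[Theorem 4.1]{Je} converge
strongly. Their limit $C^*$-algebras embed in $C^*(S_1,\dots,S_n)$, so they
are exact, MF and without nontrivial projections. The same is true of the
algebras $C^*(x)$ in Theorem 2.

\subsection{The Algebra of the Equilibrium Trace-State}

Our argument gives an embedding of $C^*(x)$ into $C^*(S_1,\dots,S_n)$, and we
do not know whether the two algebras are isomorphic. Nor do we have a formula
for $\tau_L$ in general, even for the ball $\sum X_j^2\le1$. Convexity is
used at every stage after section \ref{sec2}, so the results say nothing
about equilibrium trace-states or the equality $\ctop=\kappa$ for non-convex
relations.

\end{document}
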